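\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}

\newcommand{\ep}{\varepsilon}
\newcommand{\au}[1]{|A^{1/2}#1|}
\newcommand{\prf}{\noindent{\sc Proof.}\ }
\newcommand{\qed}{{\penalty 10000\mbox{$\quad\Box$}}\medskip}
\newcommand{\step}[1]{\subparagraph{\textmd{\emph{#1}}}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\title{Mildly degenerate Kirchhoff equations with weak dissipation:
the threshold between global existence and blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\ep u''+b(t)u'+|A^{1/2}u|^{2\gamma}Au=0$ for
every $\gamma>0$ and every unbounded nonnegative operator $A$. For
every positive nonincreasing $b$ we determine, up to a factor depending
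only on $\gamma$, how small $\ep$ must be in order that all mildly
degenerate data of a given size have a global solution. This threshold
is positive if and only if
\[
\inf_{t\geq 0}\,b(t)^{2}\Big(1+\int_{0}^{t}\frac{ds}{b(s)}\Big)>0.
\]
Below the threshold, data in $D(A^{3/4})\times D(A^{1/4})$ are enough,
and we prove decay estimates of parabolic type. Above it, there are
solutions which leave $D(A)\times D(A^{1/2})$ in finite time.

In particular, when $b(t)=(1+t)^{-p}$ with $p>1$, blow-up occurs for
every $\ep>0$. Moreover, increasing the dissipation can destroy global
solvability.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):}
35B25, 35B40, 35B44, 35L80, 35L90.

\medskip
\noindent{\bf Key words:} degenerate Kirchhoff equations, weak
dissipation, global existence, blow-up, derivative loss, energy
estimates.
\end{abstract}

\section{Introduction}

Throughout this paper $H$ is a real Hilbert space, with norm $|\cdot|$
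and scalar product $\langle\cdot,\cdot\rangle$, and $A$ is a nonnegative
self-adjoint operator on $H$ with dense domain $D(A)$. Given $\ep>0$,
$\gamma>0$, and a continuous function $b:[0,+\infty)\to(0,+\infty)$, we
study the problem
\begin{equation}\label{eq}
\ep u''(t)+b(t)u'(t)+\au{u(t)}^{2\gamma}Au(t)=0,
\end{equation}
\begin{equation}\label{data}
u(0)=u_{0},\qquad u'(0)=u_{1}.
\end{equation}
This is an abstract form of Kirchhoff's model for a damped string or
membrane with no tension at rest. The equation is degenerate because the
coefficient of $Au$ can vanish. The problem is called mildly degenerate
if
\begin{equation}\label{mdg}
A^{1/2}u_{0}\neq 0.
\end{equation}
The dissipation is called weak if $b(t)\to 0$ as $t\to+\infty$, the model
case being $b(t)=(1+t)^{-p}$. The operator is called coercive if
$A\geq\nu$ for some $\nu>0$.

For $\ep=0$ the equation is parabolic and globally solvable. One expects
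global solvability to persist for small $\ep$ unless $b$ is too weak.
Let us review what is known in this direction. The results below concern
data in $D(A)\times D(A^{1/2})$, although the classical local theory
works in $D(A^{3/4})\times D(A^{1/4})$ (see \cite{AG,AP}). A fuller
account is in the survey \cite{survey}.

\step{Constant dissipation}
Global existence for small $\ep$ goes back to \textsc{E.~H.~de Brito}
\cite{debrito} and \textsc{Y.~Yamada} \cite{yamada} for nondegenerate
equations. For (\ref{eq}) it is due to \textsc{K.~Nishihara} and
\textsc{Y.~Yamada} \cite{ny} when $\gamma\geq 1$, and to
\textsc{M.~Ghisi} \cite{ghisi1,ghisi2} when $\gamma<1$. Optimal decay
rates were found by \textsc{M.~Ghisi} and \textsc{M.~Gobbino}
\cite{gg:decay}.

\step{Nondegenerate equations with weak dissipation}
For $b(t)=(1+t)^{-p}$, global existence for small $\ep$ holds when
$p\leq 1$, by the works of \textsc{T.~Yamazaki} \cite{yamazaki} and of
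Ghisi and Gobbino \cite{gg:cwd}. This agrees with the linear theory of
effective damping (see \cite{wirth}).

\step{Degenerate equations with weak dissipation}
Let again $b(t)=(1+t)^{-p}$. \textsc{K.~Ono} \cite{ono} treated the case
$\gamma=1$, $p\leq 1/3$. Ghisi and Gobbino \cite{source} proved global
existence and decay for $\gamma>0$ and $p\leq 1$ when $A$ is coercive.
Without coerciveness they required $\gamma\geq 1$ and
$p\leq(\gamma^{2}+1)/(\gamma^{2}+2\gamma-1)$, and they outlined an
argument for $\gamma>0$ and $p\leq\gamma/(\gamma+2)$. Ghisi
\cite{ghisi3} then covered all $p\leq 1$ when $\gamma\geq 1$, by means of
a decay estimate for $\au{u}^{2\gamma-2}|Au|^{2}$. For $p>1$ it was shown
in \cite{source} that nontrivial global solutions cannot decay, and the
question of their existence was left open there and in \cite{survey}.

\step{Derivative loss and blow-up}
Linear equations whose propagation speed vanishes at one time are well
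known to lose derivatives (see \cite{yagdjian,ggr}). For Kirchhoff
equations, Ghisi and Gobbino obtained derivative loss for specially
constructed non-Lipschitz nonlinearities \cite{gg:loss}, and blow-up for
a specially constructed nonlinearity in the presence of a forcing term
\cite{gg:bill}. For local quasilinear wave equations, loss of regularity
at a degenerate point is studied in \cite{hs}.

\bigskip
In this paper we characterize the nonincreasing coefficients $b$ for
which (\ref{eq}) is globally solvable for small $\ep$, uniformly on data
of a given size. For all $\gamma>0$ and all unbounded $A$ the condition
is
\begin{equation}\label{crit}
\inf_{t\geq 0}\,b(t)^{2}\left(1+\int_{0}^{t}\frac{ds}{b(s)}\right)>0.
\end{equation}

Our first two results (Theorems~\ref{thm:ex} and~\ref{thm:decay}) give
global existence under an explicit bound on $\ep$, together with decay
estimates. They hold for data in $D(A^{3/4})\times D(A^{1/4})$, and they
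require neither coerciveness of $A$ nor differentiability or
monotonicity of $b$. For $b(t)=(1+t)^{-p}$ they cover all $\gamma>0$ and
all $p\in[0,1]$.

Our third result (Theorem~\ref{thm:bu}) shows that, for nonincreasing
$b$, the bound on $\ep$ is optimal up to a constant factor: beyond it
some solutions blow up in finite time. When $p>1$ this happens for every
$\ep>0$, so that global solutions in the class of \cite{source} do not
exist in general.

Condition (\ref{crit}) is not a lower bound on $b$. For example, it fails
for some nonincreasing $b(t)\geq(1+t)^{-2/3}$, although it holds for
$(1+t)^{-2/3}$ and even for $(1+t)^{-1}$
(Corollary~\ref{cor:powers}). The reason is that strong damping keeps the
tension high for a long time, so that a later drop of $b$ finds the
system underdamped. Indeed, in the parabolic limit the quantity
$\au{u}^{2\gamma-2}|Au|^{2}$ can be of order $1/\Phi$, where
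$\Phi=1+\int_{0}^{t}1/b$, and the oscillator $\ep y''+by'+y/\Phi=0$ with
frozen coefficients is overdamped when $4\ep<b^{2}\Phi$.

The existence proof starts from the monotone energy $P_{\ep}$ introduced
by Ghisi and used in \cite{ghisi2,gg:decay,source}, and it aims at the
estimate of \cite{ghisi3} mentioned above. We read $P_{\ep}$ in polar
coordinates, which reduces the problem to a scalar system, and we
integrate this system against a backward kernel. A spectral weight
handles rough data. The blow-up proof starts from a one-mode solution
which crosses zero. We add high frequencies which all vanish at the
crossing time, and we solve the equation backward.

We do not discuss convergence as $\ep\to 0^{+}$. The limits of the
blow-up result are stated in Remark~\ref{rmk:limits}.

\section{Statements}\label{sec:statements}

We always assume that $b$ is continuous and
\begin{equation}\label{env}
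0<b_{1}(t)\leq b(t)\leq b_{2}(t)\qquad\forall t\geq 0,
\end{equation}
where $b_{1}$ and $b_{2}$ are continuous and nonincreasing. Every bounded
positive continuous $b$ has such envelopes, and one can take
$b_{1}=b_{2}=b$ if $b$ is nonincreasing.

For $\alpha\geq 1/4$ we set $V_{\alpha}:=D(A^{\alpha+1/2})\times
D(A^{\alpha})$. An \emph{$\alpha$-solution} on an interval $I$ is a
function
\[
u\in C^{0}(I;D(A^{\alpha+1/2}))\cap C^{1}(I;D(A^{\alpha}))
\cap C^{2}(I;D(A^{\alpha-1/2}))
\]
satisfying (\ref{eq}), where $D(A^{-\beta})$ denotes the dual of
$D(A^{\beta})$. The class of \cite{source,ghisi3} is $\alpha=1/2$. We
measure the size of mildly degenerate data by
\[
\Theta_{\ep}(u_{0},u_{1}):=\left(
\frac{\ep|A^{1/4}u_{1}|^{2}+\au{u_{0}}^{2\gamma}|A^{3/4}u_{0}|^{2}}
{\au{u_{0}}^{\gamma+2}}\right)^{2}.
\]
This is nondecreasing in $\ep$, and it equals
$\lambda\au{u_{0}}^{2\gamma}$ if $Au_{0}=\lambda u_{0}$ and $u_{1}=0$.
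Finally, for positive continuous functions $f$, $g$ and for $\Theta>0$ we
set
\[
\kappa(f,g,\Theta):=\inf_{t\geq 0}\,f(t)^{2}
\left(\frac{1}{\Theta}+\int_{0}^{t}\frac{ds}{g(s)}\right).
\]
Whether $\kappa(f,g,\Theta)$ vanishes or not is independent of $\Theta$.

We begin with global existence.

\begin{thm}\label{thm:ex}
For every $\gamma>0$ there exists $\delta>0$, depending only on $\gamma$,
with the following property. Let $b$ satisfy (\ref{env}), let
$\alpha\geq 1/4$, and let $(u_{0},u_{1})\in V_{\alpha}$ satisfy
(\ref{mdg}). Let $\ep>0$ and $\Theta>0$ be such that
\begin{equation}\label{small}
\Theta_{\ep}(u_{0},u_{1})\leq\Theta,\qquad
\ep\leq\delta\,\kappa(b_{1},b_{2},\Theta).
\end{equation}

Then problem (\ref{eq}), (\ref{data}) has a unique $\alpha$-solution on
$[0,+\infty)$, and $A^{1/2}u(t)\neq 0$ for every $t\geq 0$.
\end{thm}

The decay rates are expressed through
$\Phi_{i}(t):=1+\int_{0}^{t}ds/b_{i}(s)$, $i=1,2$.

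\begin{thm}\label{thm:decay}
Let $\gamma>0$, let $b$ satisfy (\ref{env}) with
$\inf b_{1}^{2}\Phi_{2}>0$, and let $(u_{0},u_{1})\in V_{1/4}$ satisfy
(\ref{mdg}).

Then there exist positive constants $\ep_{0}$, $C_{1}$, $C_{2}$ such that
for every $\ep\in(0,\ep_{0})$ the solution is global and
\begin{equation}\label{dec1}
\frac{C_{1}}{\Phi_{1}(t)^{1/\gamma}}\leq\au{u(t)}^{2}\leq
\frac{C_{2}}{\Phi_{2}(t)^{1/(\gamma+1)}}\qquad\forall t\geq 0.
\end{equation}
If $A$ is coercive, the exponent $1/(\gamma+1)$ can be replaced by
$1/\gamma$. If $(u_{0},u_{1})\in V_{1/2}$, then for every $t\geq 0$ we
also have
\begin{equation}\label{dec2}
\au{u(t)}^{2\gamma-2}|Au(t)|^{2}\leq\frac{C_{2}}{\Phi_{2}(t)},\qquad
|u'(t)|^{2}\leq C_{2}\frac{\au{u(t)}^{2\gamma+2}}{b_{1}(t)^{2}\Phi_{2}(t)}.
\end{equation}
\end{thm}

The next result goes in the opposite direction. We say that
$(u_{0},u_{1})\in V_{\alpha}$ is a \emph{blow-up datum} if for some
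$T\in(0,+\infty)$ problem (\ref{eq}), (\ref{data}) has an
$\alpha$-solution on $[0,T)$ such that $A^{1/2}u(t)\neq 0$ on $[0,T)$ and
\[
\lim_{t\to T^{-}}\au{u(t)}=0,\qquad
\limsup_{t\to T^{-}}|A^{\alpha+1/2}u(t)|=+\infty.
\]
By uniqueness (Lemma~\ref{lemma:uniq}), a blow-up datum has no
$\alpha$-solution on $[0,T]$.

\begin{thm}\label{thm:bu}
Let $\gamma>0$ and $\Delta:=3(2e)^{2\gamma}$. Let $A$ be unbounded, and
let $b$ satisfy (\ref{env}). Let $\alpha\geq 1/4$ be such that
$\alpha>1/(2\gamma+2)$, for example $\alpha=1/2$.
\begin{enumerate}
\item[(1)] If $\ep>\Delta\,\kappa(b_{2},b_{1},\Theta)$, then there is a
blow-up datum in $V_{\alpha}$ with
$\Theta_{\ep}(u_{0},u_{1})\leq\Theta$. If $\kappa(b_{2},b_{1},\Theta)=0$,
then for every $\ep>0$ there are blow-up data of arbitrarily small norm.

\item[(2)] Let $\int_{0}^{+\infty}b<+\infty$. Then there is a bounded
subset of $V_{\alpha}$, on which $\au{u_{0}}\geq 1$, that contains a
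blow-up datum for every $\ep>0$. Moreover, if $v$ is an eigenvector of
$A$ with positive eigenvalue, then for every $\ep>0$ the pair $(v,0)$ is
a limit in $V_{\alpha}$ of blow-up data.
\end{enumerate}
\end{thm}

In order to combine these results, let $\ep_{*}(\Theta)$ be the infimum
of all $\ep>0$ for which some $(u_{0},u_{1})\in D(A)\times D(A^{1/2})$,
satisfying (\ref{mdg}) and $\Theta_{\ep}(u_{0},u_{1})\leq\Theta$, has no
global $1/2$-solution. We call $b$ \emph{admissible} if
$\ep_{*}(\Theta)>0$ for every $\Theta>0$.

\begin{cor}\label{cor:main}
Let $\gamma>0$, let $A$ be unbounded, and let $b$ satisfy (\ref{env})
with $b_{2}\leq Mb_{1}$ (so $M=1$ is allowed if $b$ is nonincreasing).
Then
\[
\delta M^{-3}\kappa(b,b,\Theta)\leq\ep_{*}(\Theta)\leq
\Delta M^{3}\kappa(b,b,\Theta)\qquad\forall\Theta>0.
\]
In particular, $b$ is admissible if and only if (\ref{crit}) holds.
\end{cor}

Our last statement concerns coefficients that oscillate freely between
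two powers.

\begin{cor}\label{cor:powers}
Let $\gamma>0$, let $A$ be unbounded, and let $0\leq q\leq p$. All
continuous functions $b$ with
\[
(1+t)^{-p}\leq b(t)\leq(1+t)^{-q}\qquad\forall t\geq 0
\]
are admissible if and only if $2p\leq q+1$. When $2p>q+1$ there is a
nonincreasing counterexample.
\end{cor}

\begin{rmk}\label{rmk:power}
\begin{em}
Let $b(t)=(1+t)^{-p}$ and let $A$ be unbounded. Then
$\ep_{*}(\Theta)=0$ for $p>1$. For $p\in[0,1]$, an elementary
minimization shows that, up to factors depending only on $\gamma$,
\[
\ep_{*}(\Theta)\approx\Theta^{-1}\quad(\Theta\geq 1),\qquad
\ep_{*}(\Theta)\approx\Theta^{-(1-p)/(1+p)}\quad(\Theta\leq 1).
\]
So for $p<1$ any given $\ep$ is allowed when $\Theta$ is small enough,
while for $p=1$ a restriction on $\ep$ persists for arbitrarily small
data. Since here $\Phi_{i}(t)\approx(1+t)^{p+1}$, estimates (\ref{dec1})
and (\ref{dec2}) imply the decay estimates of
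\cite[Theorems~2.1 and~2.2]{source}. For $\gamma\geq 1$ and data in
$V_{1/2}$ they were proved in \cite{ghisi3}.
\end{em}
\end{rmk}

\begin{rmk}\label{rmk:limits}
\begin{em}
The blow-up data depend on $\ep$. Thus Theorem~\ref{thm:bu} rules out a
uniform $\ep_{0}$. In particular, for $p>1$ no $\ep_{0}$ depending
continuously on the norms of the data and on $\au{u_{0}}^{-1}$, as in
\cite[Remark~2.4]{source}, can exist. We do not decide whether a single
datum can blow up along a sequence $\ep_{n}\to 0$. The blow-up comes from
a finite loss of derivatives at a time when the equation degenerates. We
claim nothing about its occurrence for data in
$\bigcap_{\alpha}V_{\alpha}$, or about continuation in larger spaces.
\end{em}
\end{rmk}

\section{Proofs}\label{sec:proofs}

Section~\ref{sec:prelim} contains a uniqueness result and a kernel
estimate. The a priori estimates are in Section~\ref{sec:energy}, and
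they yield Theorems~\ref{thm:ex} and~\ref{thm:decay} in
Section~\ref{sec:ex}. Section~\ref{sec:ode} deals with two ordinary
differential equations, which are used in Section~\ref{sec:bu} to prove
Theorem~\ref{thm:bu}. The corollaries are proved in
Section~\ref{sec:cor}.

Given a solution $u$, we write
\[
w(t):=\au{u(t)}^{2},\qquad c(t):=w(t)^{\gamma},\qquad
B(t):=\int_{0}^{t}b(s)\,ds.
\]

\subsection{Preliminary results}\label{sec:prelim}

The following fact is standard, and we include its short proof.

\begin{lemma}\label{lemma:uniq}
Let $u$ and $\tilde u$ be $1/4$-solutions on $[0,T]$ with the same data.
If $A^{1/2}u(t)\neq 0$ on $[0,T]$, then $u=\tilde u$.
\end{lemma}

\prf
Since $w'=2\langle A^{3/4}u,A^{1/4}u'\rangle$, the function $c$ is
positive and of class $C^{1}$. The function
$d:=(1+A)^{-1/4}(u-\tilde u)$ solves
\[
\ep d''+bd'+cAd=(\tilde c-c)(1+A)^{-1/4}A\tilde u.
\]
As $w$ is bounded away from zero, we have
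\[
|\tilde c-c|\leq C|\tilde w-w|=
C|\langle A^{3/4}(u+\tilde u),A^{1/4}(u-\tilde u)\rangle|
\leq C|(1+A)^{1/2}d|.
\]
Hence $E:=\ep|d'|^{2}+c|(1+A)^{1/2}d|^{2}$ satisfies $E'\leq CE$ and
$E(0)=0$.
\qed

In the next lemma and in Section~\ref{sec:energy} we set
\[
\phi(t):=\frac{1}{\Theta}+\int_{0}^{t}\frac{ds}{b_{2}(s)},
\]
and we assume that, for some $\eta\in(0,1/16]$,
\begin{equation}\label{eta}
\ep\leq\eta\,b_{1}(t)^{2}\phi(t)\qquad\forall t\geq 0.
\end{equation}
We often use the following consequences:
\begin{equation}\label{eta2}
\frac{1}{\sqrt{\ep\phi}}\leq\sqrt{\eta}\,\frac{b}{\ep},\qquad
\frac{\phi'}{\phi}\leq\frac{1}{b\phi}\leq\eta\,\frac{b}{\ep}.
\end{equation}

\begin{lemma}\label{lemma:kernel}
Assume (\ref{env}) and (\ref{eta}). Let $a$ be continuous on $[0,T]$,
with $b/2\leq a\leq 2b$, and let
\[
\ell(t):=\int_{t}^{T}\exp\left(-\frac{1}{\ep}\int_{t}^{s}a\right)ds,
\qquad\mbox{so that}\quad\ep\ell'=a\ell-\ep,\quad\ell(T)=0.
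\]
Then on $[0,T]$ we have
\begin{gather}
\ell\leq 4\sqrt{\eta\ep\phi}\leq 4\eta\,b\phi,\label{l1}\\
\ell(t)\geq\frac{\ep}{2b_{2}(t)}
\left[1-\exp\left(-\frac{2}{\ep}\int_{t}^{T}b_{2}\right)\right],
\label{l2}\\
\int_{0}^{T}\ell(t)\,dt\leq 2\ep\int_{0}^{T}\frac{dt}{b_{1}(t)}.
\label{l3}
\end{gather}
\end{lemma}

\prf
Let $L:=\sqrt{\eta\ep\phi}$. By (\ref{eta}) we have $bL\geq\ep$. Hence
$L\leq\eta b\phi$ and $L'=\eta\ep/(2b_{2}L)\leq 1/2$. It follows that
$\ep(4L)'\leq a\cdot 4L-\ep+(2\eta-1)\ep\leq a\cdot 4L-\ep$, where we
used the sharper bound $L'\leq\eta/2$ and $a\cdot 4L\geq 2\ep$. So
$(4L-\ell)\exp(-\ep^{-1}\int_{0}^{t}a)$ is nonincreasing. It is positive
at $T$, and this proves (\ref{l1}).

For (\ref{l2}) we use $a\leq 2b_{2}$, multiply the integrand by
$b_{2}(s)/b_{2}(t)\leq 1$, and integrate exactly. For (\ref{l3}) we
exchange the order of integration and use
$\int_{t}^{s}a\geq b_{1}(s)(s-t)/2$.
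\qed

\subsection{Basic energy estimates}\label{sec:energy}

In this section $A$ is bounded. Then (\ref{eq}) is an ordinary
differential equation with a locally Lipschitz nonlinearity, because
$z\mapsto|z|^{2\gamma}z$ is of class $C^{1}$. Its solutions are global,
since $\ep|u'|^{2}+w^{\gamma+1}/(\gamma+1)$ is nonincreasing.

Given $N\in(0,+\infty]$ we set
\[
G:=\max\{(A/N)^{1/2}-1,0\},\qquad z(t):=(1+G)^{-1/2}A^{1/2}u(t),
\]
with $G=0$ if $N=+\infty$. We also set
\[
R_{0}:=\frac{1}{|z(0)|^{2}}
\left(\ep\frac{|z'(0)|^{2}}{c(0)}+\au{z(0)}^{2}\right).
\]

\begin{prop}\label{prop:apriori}
There exist $\eta\in(0,1/16]$ and $C>0$, depending only on $\gamma$, with
the following property. Let $A$ be bounded. Assume (\ref{mdg}),
(\ref{env}), (\ref{eta}), and
\begin{equation}\label{R0}
R_{0}\leq N,\qquad c(0)R_{0}\leq\Theta.
\end{equation}

Then for every $t\geq 0$ we have
\begin{gather}
\frac{c(0)}{C}\left(1+\Theta\int_{0}^{t}\frac{ds}{b_{1}(s)}\right)^{-1}
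\leq c(t)\leq Cc(0),\qquad
\frac{|w'(t)|}{w(t)}\leq\frac{C}{\sqrt{\ep\phi(t)}},\label{p1}\\
|z(t)|^{2}\leq w(t)\leq 2|z(t)|^{2},\qquad
c(t)\frac{\au{z(t)}^{2}}{|z(t)|^{2}}\leq\frac{C}{\phi(t)},\label{p2}\\
|u(t)|\leq|u_{0}|+\sqrt{\ep/\Theta}\,|u_{1}|.\label{p3}
\end{gather}
If $N=+\infty$ and $g:=(w^{\gamma+1}/\phi)^{1/2}$, then also
\begin{equation}\label{p4}
|u'(t)|\leq g(t)\left(\frac{|u_{1}|}{g(0)}+\frac{C}{b_{1}(t)}\right).
\end{equation}
\end{prop}

\prf
Let $K_{0}:=2^{\gamma+1}\max\{1,1/\gamma\}$ and
$K_{1}:=4+\sqrt{5K_{0}}$. We impose finitely many smallness conditions on
$\eta$ along the way, all depending only on $\gamma$.

\step{Polar coordinates}
The function $z$ solves $\ep z''+bz'+cAz=0$. As long as $z\neq 0$ we set
\[
r:=|z|,\qquad\theta:=\frac{z}{r},\qquad\rho:=-\frac{r'}{r},\qquad
h:=\langle G\theta,\theta\rangle,
\]
\[
\Lambda:=\au{\theta}^{2},\qquad K:=\ep\frac{|\theta'|^{2}}{c},\qquad
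P:=\Lambda+K.
\]
Thus $w=r^{2}(1+h)$. When $N=+\infty$, $P$ is the energy $P_{\ep}$ of
\cite{source}. The equation becomes
\[
\ep\theta''+(b-2\ep\rho)\theta'+cA\theta=
(\ep\rho'-\ep\rho^{2}+b\rho)\theta.
\]
We take the scalar product with $\theta$ and with $\theta'$. Since
$\langle\theta',\theta\rangle=0$ and
$\langle\theta'',\theta\rangle=-|\theta'|^{2}$, we obtain
\begin{gather}
\ep\rho'=-(b-\ep\rho)\rho+c(P-2K),\label{rho}\\
\ep P'=-2a_{1}K,\qquad a_{1}:=b-2\ep\rho+\frac{\ep c'}{2c}.\label{P}
\end{gather}
Now let $X:=r^{-2\gamma}$ and $Y:=\rho X$. Then $cX=(1+h)^{\gamma}$, and
(\ref{rho}) gives
\begin{equation}\label{XY}
X'=2\gamma Y,\qquad\ep Y'=-a_{2}Y+cX(P-2K),\qquad
a_{2}:=b-(2\gamma+1)\ep\rho.
\end{equation}

Since $0\leq G\leq(A/N)^{1/2}$, we have $|G\theta|^{2}\leq\Lambda/N$. As
$h'=2\langle G\theta,\theta'\rangle$, it follows that
\begin{equation}\label{h}
P\leq N\quad\Longrightarrow\quad 0\leq h\leq 1\quad\mbox{and}\quad
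\ep(h')^{2}\leq 4cP.
\end{equation}
Finally $R_{0}=P(0)+\ep\rho(0)^{2}/c(0)$, so that (\ref{R0}) implies
\begin{equation}\label{init}
P(0)\leq N,\qquad\frac{P(0)}{\Theta}\leq\frac{1}{c(0)}\leq X(0),\qquad
\ep\phi(0)\rho(0)^{2}\leq 1.
\end{equation}

\step{The continuation argument}
Let $S$ be the supremum of all $\tau$ such that on $[0,\tau]$
\begin{equation}\label{boot}
r>0,\qquad\ep\phi\rho^{2}<4,\qquad\ep\phi(h')^{2}<5K_{0}.
\end{equation}
By (\ref{h}) and (\ref{init}) we have $S>0$. If $S$ is finite, then
$\rho$ is bounded on $[0,S)$, hence $r(S)>0$ and the estimates below hold
also at $S$. Up to time $S$ we have
\begin{equation}\label{wprime}
\frac{|w'|}{w}\leq 2|\rho|+|h'|\leq\frac{K_{1}}{\sqrt{\ep\phi}}.
\end{equation}
By (\ref{eta2}), if $\eta$ is small, the functions $a_{1}$, $a_{2}$ and
$b-\ep\rho$ lie between $b/2$ and $2b$. Therefore $P$ is nonincreasing,
the conclusions of (\ref{h}) hold, and $1\leq cX\leq 2^{\gamma}$.

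\step{Estimate from below for $X$}
Let $T\leq S$ be finite, and let $\ell$ be the kernel of
Lemma~\ref{lemma:kernel} with $a=a_{2}$. By (\ref{XY}) we have
$\ep(X+2\gamma\ell Y)'=2\gamma\ell cX(P-2K)$, and hence
\begin{equation}\label{duhamel}
X(T)=X(0)\big(1+2\gamma\ell(0)\rho(0)\big)+
\frac{2\gamma}{\ep}\int_{0}^{T}\ell\,cX\,(P-2K)\,dt.
\end{equation}
By (\ref{l1}) and (\ref{init}) we have
$\ell(0)|\rho(0)|\leq 4\sqrt{\eta}$. Let us set
\[
J:=\int_{0}^{T}\frac{P}{b_{2}}\,dt,\qquad
I:=\frac{P(0)}{\Theta}+J\leq X(0)+J.
\]
Since $(P\phi)'=P'\phi+P/b_{2}$ and $P'\leq 0$, we find that
\begin{equation}\label{I}
P\phi\leq I\quad\mbox{on }[0,T],\qquad\int_{0}^{T}(-P')\phi\,dt\leq I.
\end{equation}
By (\ref{eta}) the first inequality gives
$P/b_{2}\leq\eta Ib_{2}/\ep$. Then (\ref{l2}) yields
\[
\frac{1}{\ep}\int_{0}^{T}\ell P\,dt\geq\frac{J}{2}-\frac{\eta I}{2}
\int_{0}^{T}\frac{b_{2}(t)}{\ep}
\exp\left(-\frac{2}{\ep}\int_{t}^{T}b_{2}\right)dt
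\geq\frac{J}{2}-\frac{\eta I}{4}.
\]
On the other hand, (\ref{P}), (\ref{l1}) and (\ref{I}) yield
\[
\frac{2}{\ep}\int_{0}^{T}\ell K\,dt=
\int_{0}^{T}\frac{\ell}{a_{1}}(-P')\,dt\leq
8\eta\int_{0}^{T}(-P')\phi\,dt\leq 8\eta I.
\]
Inserting these bounds in (\ref{duhamel}) we obtain, for small $\eta$,
\begin{equation}\label{Xlow}
X(T)\geq(1-8\gamma\sqrt{\eta})X(0)+\gamma J-
\gamma\left(\tfrac{1}{2}+2^{\gamma+4}\right)\eta I
\geq\tfrac{1}{2}\big(X(0)+\gamma J\big).
\end{equation}
Since $c\leq 2^{\gamma}/X$ and $P(T)\phi(T)\leq X(0)+J$, and $T$ is
arbitrary, we conclude that up to time $S$
\begin{equation}\label{key}
cP\phi\leq K_{0}.
\end{equation}

\step{Proof that $S=+\infty$}
Assume that $S$ is finite. By (\ref{h}) and (\ref{key}) we have
$\ep\phi(h')^{2}\leq 4K_{0}$ at time $S$. So necessarily
$\ep\phi\rho^{2}=4$ and $(\ep\phi\rho^{2})'\geq 0$ at time $S$. But
$|P-2K|\leq P$, hence (\ref{rho}), (\ref{key}) and (\ref{eta2}) give at
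that time
\[
(\ep\phi\rho^{2})'\leq-b\phi\rho^{2}+2K_{0}|\rho|+\ep\phi'\rho^{2}
\leq\frac{4b}{\ep}\left(-1+K_{0}\sqrt{\eta}+\eta\right).
\]
This is negative for small $\eta$, a contradiction.

\step{Proof of (\ref{p1}) and (\ref{p2})}
Estimates (\ref{p2}) follow from $0\leq h\leq 1$ and (\ref{key}). The
bound on $w'$ is (\ref{wprime}). By (\ref{Xlow}) we have
$c\leq 2^{\gamma+1}/X(0)\leq 2^{\gamma+1}c(0)$. Finally, (\ref{duhamel})
and (\ref{l3}) give
\[
\frac{1}{c(T)}\leq X(T)\leq 2X(0)+
2^{\gamma+2}\gamma P(0)\int_{0}^{T}\frac{dt}{b_{1}(t)},
\]
where $X(0)\leq 2^{\gamma}/c(0)$ and $P(0)\leq\Theta/c(0)$.

\step{Proof of (\ref{p3})}
Given $T>0$, let now $\ell$ be the kernel with $a=b$. Then
$\ep(u+\ell u')'=-\ell cAu$, and therefore
\[
\left(|u+\ell u'|^{2}\right)'=-\frac{2\ell cw}{\ep}
\left(1+\frac{\ell w'}{2w}\right).
\]
This is nonpositive for small $\eta$, because
$\ell|w'|/(2w)\leq 2K_{1}\sqrt{\eta}$ by (\ref{l1}) and (\ref{wprime}).
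Hence $|u(T)|\leq|u_{0}+\ell(0)u_{1}|$, and
$\ell(0)\leq\sqrt{\ep/\Theta}$ by (\ref{l1}).

\step{Proof of (\ref{p4})}
When $N=+\infty$, (\ref{key}) implies $|cAu|\leq\sqrt{K_{0}}\,g$. By
(\ref{wprime}) and (\ref{eta2}) we have $|g'|/g\leq b/(2\ep)$ for small
$\eta$. So $g(s)\leq g(t)e^{(B(t)-B(s))/(2\ep)}$ for $s\leq t$.
Integrating $\ep u''+bu'=-cAu$ we get
\[
|u'(t)|\leq|u_{1}|e^{-B(t)/\ep}+\frac{\sqrt{K_{0}}\,g(t)}{\ep}
\int_{0}^{t}e^{-(B(t)-B(s))/(2\ep)}\,ds.
\]
Since $e^{-B(t)/\ep}\leq g(t)/g(0)$ and $B(t)-B(s)\geq b_{1}(t)(t-s)$,
this proves (\ref{p4}).
\qed

\subsection{Proof of Theorems~\ref{thm:ex} and~\ref{thm:decay}}
\label{sec:ex}

\step{Choice of $N$}
Let first $A$ be bounded. We set
\[
E_{0}:=\frac{1}{w(0)}\left(\ep\frac{|A^{1/4}u_{1}|^{2}}{c(0)}+
|A^{3/4}u_{0}|^{2}\right),\qquad N:=4E_{0}^{2},
\]
so that $c(0)N=4\Theta_{\ep}(u_{0},u_{1})$. From $G\leq(A/N)^{1/2}$ we get
\[
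w(0)-|z(0)|^{2}\leq\langle GAu_{0},u_{0}\rangle\leq
N^{-1/2}|A^{3/4}u_{0}|^{2}\leq w(0)/2.
\]
From $1+G\geq(A/N)^{1/2}$ we get
$|z'(0)|^{2}\leq\sqrt{N}|A^{1/4}u_{1}|^{2}$ and
$\au{z(0)}^{2}\leq\sqrt{N}|A^{3/4}u_{0}|^{2}$. It follows that
\begin{equation}\label{choice}
R_{0}\leq 2\sqrt{N}E_{0}=N,\qquad
c(0)R_{0}\leq 4\Theta_{\ep}(u_{0},u_{1}).
\end{equation}

\step{Global existence}
Let $\delta:=\eta/8$, and let $A$ be arbitrary. Let $\Pi_{n}$ be the
spectral projection of $A$ onto $[0,n]$, and let $u_{n}$ (for large $n$)
be the solution in $\Pi_{n}H$ with data $(\Pi_{n}u_{0},\Pi_{n}u_{1})$.
For large $n$ these data are mildly degenerate and have size at most
$2\Theta$. Moreover (\ref{small}) implies
$\ep\leq\eta\,\kappa(b_{1},b_{2},8\Theta)$. By (\ref{choice}),
Proposition~\ref{prop:apriori} applies to $u_{n}$ with $8\Theta$ in place
of $\Theta$.

By (\ref{p1}), on every interval $[0,T]$ the coefficients
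$c_{n}:=\au{u_{n}}^{2\gamma}$ are bounded in $C^{1}$ and bounded away
from zero, uniformly in $n$. Along a subsequence they converge locally
uniformly to a positive function $c$. By the spectral theorem,
\[
u_{n}(t)=y_{0,n}(t,A)\Pi_{n}u_{0}+y_{1,n}(t,A)\Pi_{n}u_{1},
\]
where $y_{0,n}(\cdot,\lambda)$ and $y_{1,n}(\cdot,\lambda)$ solve
$\ep y''+by'+c_{n}\lambda y=0$ with data $(1,0)$ and $(0,1)$. For each
$\lambda$ these functions converge in $C^{1}([0,T])$ to the corresponding
solutions with coefficient $c$. Moreover the energy
$E:=\ep(y')^{2}+c_{n}(1+\lambda)y^{2}$ satisfies $E'\leq CE$ on $[0,T]$,
with $C$ independent of $n$ and $\lambda$.

By dominated convergence, $(u_{n},u_{n}')$ converges in
$C^{0}([0,T];V_{\alpha})$ to $(u,u')$, where $u$ solves
$\ep u''+bu'+cAu=0$ with data (\ref{data}). In particular
$c=\au{u}^{2\gamma}$, so $u$ is a global $\alpha$-solution with
$A^{1/2}u\neq 0$. Uniqueness follows from Lemma~\ref{lemma:uniq}. This
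proves Theorem~\ref{thm:ex}.

\step{Decay estimates}
We choose $\Theta\geq\Theta_{1}(u_{0},u_{1})$. If the data are in
$V_{1/2}$, we also require
$\Theta\geq\au{u_{1}}^{2}/w(0)+w(0)^{\gamma-1}|Au_{0}|^{2}$. Let
$\ep_{0}:=\min\{1,\delta\kappa(b_{1},b_{2},\Theta)\}$, which is positive.
For $\ep<\ep_{0}$ the construction above applies. It is enough to prove
the estimates for the approximating solutions, uniformly in $n$ and
$\ep$, and we drop the index $n$. Note that $\phi$ is comparable with
$\Phi_{2}$.

The lower bound in (\ref{dec1}) is contained in (\ref{p1}). We have
$z=A^{1/2}\tilde u$ with $|\tilde u|\leq|u|$, so that
$|z|^{2}\leq\au{z}\,|u|$. Hence (\ref{p2}) gives
$w^{\gamma+1}\leq C|u|^{2}/\phi$, and the upper bound follows from
(\ref{p3}). If $A\geq\nu$, then (\ref{p2}) gives
$\nu w^{\gamma}\leq C/\phi$.

If the data are in $V_{1/2}$, then for large $n$ assumption (\ref{R0})
holds also with $N=+\infty$ (and $8\Theta$ in place of $\Theta$). In this
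case (\ref{p2}) and (\ref{p4}) give (\ref{dec2}), because
$b_{1}(t)\leq b_{1}(0)$.
\qed

\subsection{Two ordinary differential equations}\label{sec:ode}

One-mode solutions are governed by the problem
\begin{equation}\label{scalar}
\ep x''+b(t)x'+\lambda_{0}|x|^{2\gamma}x=0,\qquad
x(0)=x_{0}>0,\quad x'(0)=0,
\end{equation}
where $\lambda_{0}>0$. Its solution is global. The next lemma uses the
classical Riccati substitution to show that it crosses zero.

\begin{lemma}\label{lemma:zero}
Assume (\ref{env}), and let $\lambda_{0}>0$.
\begin{enumerate}
\item[(1)] If $\ep>\Delta\kappa(b_{2},b_{1},\Theta)$, then there exists
$x_{0}>0$ with $\lambda_{0}x_{0}^{2\gamma}\leq\Theta/2$ such that $x$ has
a zero.
\item[(2)] If $\int_{0}^{+\infty}b<+\infty$, then $x$ has a zero for all
$\ep>0$ and $x_{0}>0$.
\end{enumerate}
\end{lemma}

\prf
Suppose that $x>0$ on $[0,+\infty)$. Then $e^{B/\ep}x'$ is strictly
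decreasing, so $x'<0$ for $t>0$. If $B$ is bounded, then $x'$ stays below
a negative constant for $t\geq 1$, which is absurd. This proves (2).

To prove (1), let $\rho:=-x'/x\geq 0$ and $Q:=\lambda_{0}x^{2\gamma}$.
Then
\[
\ep\rho'=\ep\rho^{2}-b\rho+Q,\qquad Q'=-2\gamma\rho Q.
\]
We have $\ep\rho\leq b_{2}$ everywhere. Indeed, if
$\ep\rho(t_{0})>b_{2}(t_{0})$, then the inequality
$\ep\rho'\geq\rho(\ep\rho-b_{2}(t_{0}))$, valid for $t\geq t_{0}$, makes
$\rho$ blow up in finite time.

Let us fix $t_{0}\geq 0$ and put $m:=b_{2}(t_{0})$. On the interval
$[t_{0},t_{0}+\ep/m]$ we have $0\leq\ep\rho\leq m$. Hence
$Q\geq e^{-2\gamma}Q(t_{0})$ and
$\ep\rho'\geq e^{-2\gamma}Q(t_{0})-m^{2}/(4\ep)$ there. Integrating over
this interval we obtain
\begin{equation}\label{Qup}
\ep Q(t_{0})\leq\tfrac{5}{4}e^{2\gamma}b_{2}(t_{0})^{2}.
\end{equation}

Now let $\Psi:=\Theta^{-1}+\int_{0}^{t_{0}}1/b_{1}$, where $t_{0}$ is
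chosen so that $\ep>\Delta b_{2}(t_{0})^{2}\Psi$. We choose $x_{0}$ so
that $Q(0)=1/(2\Psi)\leq\Theta/2$. Since $Qx\leq Q(0)x_{0}$, we have
\[
-x'(t)\leq\frac{Q(0)x_{0}}{\ep}\int_{0}^{t}e^{-b_{1}(t)(t-s)/\ep}\,ds
\leq\frac{Q(0)x_{0}}{b_{1}(t)}.
\]
Hence $x(t_{0})\geq x_{0}/2$ and $Q(t_{0})\geq 4^{-\gamma}/(2\Psi)$. Then
(\ref{Qup}) gives
$\ep\leq\frac{5}{2}(2e)^{2\gamma}b_{2}(t_{0})^{2}\Psi$, a contradiction.
\qed

The second equation is linear, and it describes one frequency near a
degeneracy. We use the reversed time $s=T-t$, and dots denote derivatives
with respect to $s$. We set
\[
\|f\|_{S}:=\max_{[0,S]}|f|+\int_{0}^{S}|\dot f|\,ds,\qquad
s_{\lambda}:=\lambda^{-1/(2\gamma+2)}.
\]
The norm $\|\cdot\|_{S}$ is submultiplicative. If $f\in C^{2}([0,S])$ and
$f(0)=0$, then $f(s)/s=\int_{0}^{1}\dot f(\tau s)\,d\tau$ is of class
$C^{1}$, and
\begin{equation}\label{hardy}
\|f/s\|_{S}\leq\|\dot f\|_{S}.
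\end{equation}

The division into zones and the corrected energy in the next proof are
standard tools for weakly hyperbolic equations (see \cite{yagdjian}).
What we need is that the constants depend on $k$ only through its bounds
and its total variation.

\begin{lemma}\label{lemma:lin}
Let $0<S\leq T$, and let $k\in C^{1}([0,S])$ satisfy $k\geq 1/M$ and
$\|k\|_{S}\leq M$. For $\lambda>0$, let $\psi=\psi_{\lambda}$ solve
\begin{equation}\label{lin}
\ep\ddot\psi-b(T-s)\dot\psi+\lambda s^{2\gamma}k(s)^{\gamma}\psi=0,
\qquad\psi(0)=0,\quad\dot\psi(0)=1.
\end{equation}

Then there exist positive constants $\sigma$ and $C$, depending only on
$\gamma$, $\ep$, $b$, $T$, $M$, such that
\begin{gather}
\psi(s)\geq s/2\qquad\forall s\in[0,\min\{S,\sigma s_{\lambda}\}],
\label{lin1}\\
\dot\psi^{2}+\lambda s^{2\gamma}\psi^{2}\leq
C\big(1+(s/s_{\lambda})^{\gamma}\big)\qquad\forall s\in[0,S],
\label{lin2}\\
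\|\psi^{2}/s^{2}\|_{S}\leq C.\label{lin3}
\end{gather}
\end{lemma}

\prf
Let $\beta(s):=b(T-s)/\ep$ and
$\omega:=(\lambda s^{2\gamma}k^{\gamma}/\ep)^{1/2}$. Then
$\ddot\psi=\beta\dot\psi-\omega^{2}\psi$, and $s\omega$ is comparable with
$(s/s_{\lambda})^{\gamma+1}$.

\step{The zone $s\leq\sigma s_{\lambda}$}
We have
\[
\dot\psi(s)\,e^{-\int_{0}^{s}\beta}=
1-\int_{0}^{s}e^{-\int_{0}^{\tau}\beta}\,\omega(\tau)^{2}\psi(\tau)\,d\tau.
\]
As long as $\psi\geq 0$ this gives $\dot\psi\leq C$ and $\psi\leq Cs$. So
the last integral is at most $C\sigma^{2\gamma+2}$, which is at most
$1/2$ for small $\sigma$. Hence $1/2\leq\dot\psi\leq C$ in the whole
zone, and $\int|\ddot\psi|\leq C$ there. This proves (\ref{lin1}). It
also proves (\ref{lin2}) and, by (\ref{hardy}), estimate (\ref{lin3}) in
this zone.

\step{The zone $s\geq\sigma s_{\lambda}$}
The energy $E:=\omega\psi^{2}+\dot\psi^{2}/\omega$ satisfies
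$E(\sigma s_{\lambda})\leq Cs_{\lambda}$, $|\psi\dot\psi|\leq E/2$, and
\[
\dot E=2\beta\frac{\dot\psi^{2}}{\omega}+
\left(\frac{\gamma}{s}+\frac{\gamma\dot k}{2k}\right)
\left(\omega\psi^{2}-\frac{\dot\psi^{2}}{\omega}\right).
\]
Let $\chi:=\gamma/(s\omega)\leq C(s_{\lambda}/s)^{\gamma+1}$, and let us
fix a constant $\sigma_{1}>\sigma$ such that $\chi\leq 1$ for
$s\geq\sigma_{1}s_{\lambda}$. For $s\leq\sigma_{1}s_{\lambda}$, the
inequality $\dot E\leq C(1+|\dot k|+1/s)E$ gives $E\leq Cs_{\lambda}$.

For $s\geq\sigma_{1}s_{\lambda}$ we use $F:=E+\chi\psi\dot\psi$, which
lies between $E/2$ and $3E/2$. In its derivative the terms with
$\gamma/s$ cancel, and we get
\[
\dot F=2\beta\frac{\dot\psi^{2}}{\omega}+\frac{\gamma\dot k}{2k}
\left(\omega\psi^{2}-\frac{\dot\psi^{2}}{\omega}\right)+
(\dot\chi+\beta\chi)\psi\dot\psi\leq
C\left(1+|\dot k|+\frac{\chi}{s}\right)F.
\]
The last coefficient has a bounded integral. Hence $E\leq Cs_{\lambda}$
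in the whole zone.

Multiplying by $\omega$ we obtain (\ref{lin2}). Moreover
$|\psi\dot\psi|\leq Cs_{\lambda}$ and $\psi^{2}\leq Cs_{\lambda}^{2}$. So
$\psi^{2}/s^{2}$ is bounded, and its derivative is bounded in absolute
value by $Cs_{\lambda}/s^{2}$, whose integral over this zone is bounded.
This completes the proof of (\ref{lin3}).
\qed

\subsection{Proof of Theorem~\ref{thm:bu}}\label{sec:bu}

The main step is to show that every one-mode solution with a zero can be
perturbed into a solution which blows up.

\begin{prop}\label{prop:bu}
Let $A$ and $\alpha$ be as in Theorem~\ref{thm:bu}, and let $\ep>0$. Let
$\lambda_{0}>0$ belong to the spectrum of $A$, and assume that the
solution of (\ref{scalar}) has a first zero $T$.

Then there exists $C$ with the following property. For every small enough
$\tau>0$, and every unit vector $e_{0}$ in the spectral subspace of
$[\lambda_{0}-\tau,\lambda_{0}+\tau]$, there is a blow-up datum
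$(u_{0},u_{1})$ such that
\begin{equation}\label{close}
\big\|(u_{0},u_{1})-(x_{0}\lambda_{0}^{-1/2}e_{0},0)\big\|_{V_{\alpha}}
\leq C\tau.
\end{equation}
\end{prop}

\prf
We take $\tau\leq\min\{1,\lambda_{0}/2\}$. Constants in this proof do not
depend on $\tau$, $e_{0}$, or the parameters $n$ and $S$ introduced
below.

\step{Preliminaries and notations}
By uniqueness for (\ref{scalar}) we have $\xi:=-x'(T)>0$. Let
$\bar y(s):=x(T-s)$ and $\bar k:=(\bar y/s)^{2}$. The function $\bar k$ is
of class $C^{1}$ and positive on $[0,T]$, and we set
$m:=\frac{1}{2}\min\bar k$. Note that $\bar y/\xi$ solves (\ref{lin})
with $\lambda=\lambda_{0}$ and $k=\bar k$.

Since $A$ is unbounded, its spectrum contains points
$\lambda_{j}\geq 4\lambda_{j-1}$, $j\geq 1$. Let $e_{j}$ be a unit vector
in the spectral subspace of $[\lambda_{j}/2,2\lambda_{j})$. These
intervals and $[\lambda_{0}-\tau,\lambda_{0}+\tau]$ are pairwise
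disjoint. We set
\[
\xi_{j}^{2}:=j\,\lambda_{j}^{-2\alpha}s_{\lambda_{j}}^{-2},\qquad
v_{n}:=\xi e_{0}+\tau\sum_{j=1}^{n}\xi_{j}e_{j}.
\]
Since $2\alpha>1/(\gamma+1)$ and $\lambda_{j}$ grows at least
geometrically, we have
\begin{equation}\label{sums}
\sum_{j}\xi_{j}^{2}<+\infty,\qquad
\sum_{j}\xi_{j}^{2}\lambda_{j}^{2\alpha-1}s_{\lambda_{j}}^{-\gamma}
=\sum_{j}j\,s_{\lambda_{j}}^{\gamma}<+\infty.
\end{equation}
In particular $v_{n}$ converges in $H$ to a vector $v$.

Let $z_{n}$ solve
\begin{equation}\label{back}
\ep\ddot z-b(T-s)\dot z+|z|^{2\gamma}Az=0,\qquad z(0)=0,\quad
\dot z(0)=v_{n}.
\end{equation}
This is an ordinary differential equation in the spectral subspace of
$[\lambda_{0}/2,2\lambda_{n}]$. Its solution exists on $[0,T]$, because
$\ep|A^{-1/2}\dot z|^{2}+|z|^{2\gamma+2}/(\gamma+1)$ grows at most
exponentially. The function $k_{n}:=|z_{n}/s|^{2}$ is of class $C^{1}$ on
$[0,T]$.

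\step{Uniform estimate on $k_{n}$}
We claim that, for small $\tau$ and every $n$,
\begin{equation}\label{claim}
\|k_{n}-\bar k\|_{T}\leq C\tau<m.
\end{equation}
The quantity $\|k_{n}-\bar k\|_{S}$ is continuous in $S$, and for $S=0$
it is at most $C\tau^{2}$. So it suffices to prove that
$\|k_{n}-\bar k\|_{S}\leq m$ implies $\|k_{n}-\bar k\|_{S}\leq C\tau$.

Under this assumption Lemma~\ref{lemma:lin} applies to $k=k_{n}$, with
$M$ depending only on $\bar k$. We have $z_{n}(s)=\psi_{A}(s)v_{n}$ in
the sense of the functional calculus, and hence
\[
k_{n}(s)=\int\frac{\psi_{\lambda}(s)^{2}}{s^{2}}\,d\mu_{n}(\lambda),
\]
where $\mu_{n}$ is the spectral measure of $v_{n}$. This measure has mass
$\xi^{2}$ in $[\lambda_{0}-\tau,\lambda_{0}+\tau]$, and mass at most
$C\tau^{2}$ elsewhere. By Gronwall's lemma,
\begin{equation}\label{near}
\|\psi_{\lambda}-\psi_{\lambda_{0}}\|_{C^{2}([0,S])}\leq C\tau
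\qquad\mbox{if }|\lambda-\lambda_{0}|\leq\tau.
\end{equation}
Let $y:=\xi\psi_{\lambda_{0}}$. Using (\ref{near}) and (\ref{hardy}) for
$\lambda$ near $\lambda_{0}$, and (\ref{lin3}) for the other values of
$\lambda$, we obtain
\begin{equation}\label{rest}
\|k_{n}-y^{2}/s^{2}\|_{S}\leq C\tau.
\end{equation}

Now let $d:=y-\bar y$, so that $d(0)=\dot d(0)=0$. Both $y/s$ and
$\bar y/s$ are bounded, and both $k_{n}$ and $\bar k$ are bounded and at
least $m$. Hence (\ref{rest}) gives
$|k_{n}^{\gamma}-\bar k^{\gamma}|\leq C(|d|/s+\tau)$. Subtracting the
equations for $y$ and $\bar y$ we find that
\[
|\ddot d(s)|\leq C\Big(\max_{[0,s]}|\dot d|+\tau\Big).
\]
By Gronwall's lemma,
\begin{equation}\label{dsmall}
\|y-\bar y\|_{C^{2}([0,S])}\leq C\tau.
\end{equation}
Together with (\ref{hardy}) and (\ref{rest}), this gives
$\|k_{n}-\bar k\|_{S}\leq C\tau$, and (\ref{claim}) is proved.

\step{Passage to the limit}
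By (\ref{claim}) and Helly's theorem, a subsequence of $k_{n}$ converges
pointwise and boundedly to a function $k\geq m$. For each $\lambda$, the
corresponding solutions of (\ref{lin}) converge in $C^{1}([0,T])$ to the
solution with coefficient $k$, which from now on we denote by
$\psi_{\lambda}$. Estimates (\ref{lin1}), (\ref{lin2}) and
$|\psi_{\lambda}|\leq Cs$ pass to the limit, and so do (\ref{near}) and
(\ref{dsmall}) in the $C^{1}$ norm.

By dominated convergence, $z_{n}(s)\to z(s):=\psi_{A}(s)v$ uniformly in
$H$. Hence $|z|^{2}=s^{2}k$. In particular the coefficient
$s^{2\gamma}k^{\gamma}=|z|^{2\gamma}$ is continuous, and $|z(s)|$ is
comparable with $s$.

For $0<s_{0}\leq s\leq T$ and $\lambda\geq\lambda_{0}/2$, estimate
(\ref{lin2}) gives
\begin{equation}\label{dom}
\lambda^{2\alpha}\psi_{\lambda}^{2}+\lambda^{2\alpha-1}\dot\psi_{\lambda}^{2}
\leq C(s_{0})\,\lambda^{2\alpha-1}s_{\lambda}^{-\gamma}.
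\end{equation}
By (\ref{sums}) and dominated convergence,
\[
u(t):=A^{-1/2}z(T-t)
\]
is therefore an $\alpha$-solution of (\ref{eq}) on $[0,T)$. Here
$A^{-1/2}$ is harmless, since everything takes place in the spectral
subspace of $[\lambda_{0}/2,+\infty)$. Moreover $\au{u(t)}$ is comparable
with $T-t$.

\step{Blow-up and initial data}
For large $j$ let $\hat s_{j}:=\sigma s_{2\lambda_{j}}\leq T$. By
(\ref{lin1}) we have $\psi_{\lambda}(\hat s_{j})\geq\hat s_{j}/2$ for
every $\lambda\in[\lambda_{j}/2,2\lambda_{j})$. Hence
\[
|A^{\alpha+1/2}u(T-\hat s_{j})|^{2}\geq
\left(\frac{\lambda_{j}}{2}\right)^{2\alpha}\tau^{2}\xi_{j}^{2}\,
\frac{\hat s_{j}^{2}}{4}\geq\frac{\tau^{2}j}{C}\to+\infty.
\]
So $(u(0),u'(0))$ is a blow-up datum.

By (\ref{dom}) with $s_{0}=T$ and (\ref{sums}), its part with spectrum in
$[2\lambda_{0},+\infty)$ has norm at most $C\tau$ in $V_{\alpha}$. For
$|\lambda-\lambda_{0}|\leq\tau$, estimates (\ref{near}) and
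(\ref{dsmall}) give
$|\xi\psi_{\lambda}(T)-x_{0}|+|\xi\dot\psi_{\lambda}(T)|\leq C\tau$. This
proves (\ref{close}).
\qed

We can now prove Theorem~\ref{thm:bu}. Let us fix $\lambda_{0}>0$ in the
spectrum of $A$. Then unit vectors $e_{0}$ as in
Proposition~\ref{prop:bu} exist for every $\tau>0$. By (\ref{close}), as
$\tau\to 0^{+}$ we have $\au{u_{0}}\to x_{0}$ and
$\Theta_{\ep}(u_{0},u_{1})\to\lambda_{0}x_{0}^{2\gamma}$.

For statement (1) we take $x_{0}$ from Lemma~\ref{lemma:zero}(1) and
$\tau$ small. If $\kappa(b_{2},b_{1},\Theta)=0$, we can do this for every
$\ep>0$ and for arbitrarily small $\Theta$, hence with arbitrarily small
$x_{0}$.

For statement (2) we use Lemma~\ref{lemma:zero}(2) with $x_{0}=2$, and we
take $\tau$ small depending on $\ep$. If $v$ is an eigenvector with
positive eigenvalue, we take instead this eigenvalue as $\lambda_{0}$,
together with $e_{0}=v/|v|$ and $x_{0}=\lambda_{0}^{1/2}|v|$, and we let
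$\tau\to 0^{+}$.
\qed

\subsection{Proof of the corollaries}\label{sec:cor}

Theorems~\ref{thm:ex} and~\ref{thm:bu} with $\alpha=1/2$ give
\begin{equation}\label{both}
\delta\,\kappa(b_{1},b_{2},\Theta)\leq\ep_{*}(\Theta)\leq
\Delta\,\kappa(b_{2},b_{1},\Theta).
\end{equation}
If $b_{2}\leq Mb_{1}$, then $b/M\leq b_{1}$ and $b_{2}\leq Mb$, and
Corollary~\ref{cor:main} follows.

For Corollary~\ref{cor:powers} we take $b_{1}(t)=(1+t)^{-p}$ and
$b_{2}(t)=(1+t)^{-q}$. Then $b_{1}^{2}\Phi_{2}$ is comparable with
$(1+t)^{q+1-2p}$. So $b$ is admissible when $2p\leq q+1$, by
(\ref{both}).

When $2p>q+1$ we define a counterexample by induction, starting from
$t_{0}=0$ and $b(0)=1$. Suppose that $b$ is defined on $[0,t_{n}]$, with
$b(t_{n})=(1+t_{n})^{-p}$. For some $t_{n+1}\geq t_{n}+1$ to be chosen,
we set on $[t_{n},t_{n+1}]$
\[
b(t):=\max\Big\{(1+t)^{-p},\ \min\{1,t_{n+1}-t\}\cdot
\min\{b(t_{n}),(1+t)^{-q}\}\Big\}.
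\]
This function is continuous and nonincreasing, it lies between the two
powers, and $b(t_{n+1})=(1+t_{n+1})^{-p}$. Moreover
\[
b(t_{n+1})^{2}\left(1+\int_{0}^{t_{n+1}}\frac{ds}{b(s)}\right)\leq
C_{n}(1+t_{n+1})^{q+1-2p}+(1+t_{n+1})^{-p},
\]
where $C_{n}$ does not depend on $t_{n+1}$. We choose $t_{n+1}$ so large
that the right-hand side is less than $1/(n+1)$. Then (\ref{crit}) fails,
and $b$ is not admissible by Corollary~\ref{cor:main}.
\qed

\end{document}
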